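# Counting automorphic forms on norm one tori: error terms beyond Walfisz

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the size of the error term in the Brooks–Petrow count of automorphic forms on norm one tori, up to a power of $\log\log$. The proof rests on a new estimate for sawtooth sums with multiplicative coefficients. The same estimate gives the error term $O(x(\log\log x)^2\log\log\log x)$ for $\sum_{n\le x}\varphi(n)$ and $\sum_{n\le x}\sigma(n)$, removing the factor $(\log x)^{2/3}$ from the bounds of Walfisz and Liu. All results are unconditional.

## 1. Introduction

Write $\log_2=\log\log$ and $\log_3=\log\log\log$. Let $K$ be an imaginary quadratic field with discriminant $d_K$, class number $h_K$, quadratic character $\chi$ and $w_K$ units.

Let $\mathcal N_1(X)$ be the number of automorphic characters of the norm one torus of $K/\mathbb Q$ with analytic conductor at most $X$, normalized as in [BP]. Let $\mathcal N_0(X)$ count those that are trivial at infinity. Put $Y=X/|d_K|$ and define $E_0,E_1$ by
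$$
\mathcal N_0(X)=\frac{h_K}{w_K}\Big(\frac{Y}{\zeta_K(2)}+E_0(Y)\Big),\qquad
\mathcal N_1(X)=\frac{h_K}{w_K}\Big(\frac{2\zeta(2)-1}{\zeta_K(2)}\,Y+E_1(Y)\Big).
$$

### Previous results

Brooks and Petrow [BP] proved $E_0(Y)\ll Y^{2/3}(\log Y)^2$ and $E_1(Y)\ll Y^{2/3}(\log Y)^3$, uniformly in $K$. Petrow [P] extended the asymptotic formula to all tori over number fields. His error term saves an unspecified power when the relevant cases of Artin's conjecture hold.

An elementary convolution argument applied to the generating series in [BP] already gives $E_i(Y)\ll Y^{1/2}(\log Y)^2$. Beyond that point the problem is a twisted form of the classical one for Euler's function, so the real benchmarks are the following. Put $\psi(t)=\{t\}-\frac12$.

* For $\sum_{n\le x}\sigma(n)$, the best error term is $O(x(\log x)^{2/3})$, due to Walfisz [W] in 1963. See [BD] for its status in 2026.
* For $\sum_{n\le x}\varphi(n)$, the best is $O(x(\log x)^{2/3}(\log_2x)^{1/3})$, due to Liu [L], who refined [W].
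* Suzuki [S], improving Pétermann [Pé], bounded sums $\sum g(n)\psi(x/n)/n$ by $O((\log x)^{2\kappa/3}(\log_2x)^{\kappa/3})$. Here $g$ is multiplicative, $g(p)$ varies slowly, and $\sum_{n\le x}|g(n)|/n\ll(\log x)^\kappa$.

The exponent $2/3$ arises because Vinogradov's method gives no cancellation in $\sum_{n\le N}e^{2\pi ix/n}$ when $\log N<(\log x)^{2/3}$.

### New results

We remove the power of the logarithm altogether.

**Theorem 1.** *Let $i\in\{0,1\}$ and $Y\ge100$.*

*(a) With an absolute implied constant, $E_i(Y)\ll Y^{1/2}(\log_2Y)^3(\log_3Y)^2$.*

*(b) For each $K$, $E_i(Y)\ll_K Y^{1/2}(\log_2Y)^2\log_3Y$.*

*(c) For each $K$, $E_i(Y)=\Omega_\pm\big(Y^{1/2}(\log_2Y)^{1/2}\big)$ as $Y\to\infty$.*

**Theorem 2.** *For $x\ge100$,*
$$
\sum_{n\le x}\varphi(n)=\frac{3x^2}{\pi^2}+O\big(x(\log_2x)^2\log_3x\big),\qquad
\sum_{n\le x}\sigma(n)=\frac{\pi^2x^2}{12}+O\big(x(\log_2x)^2\log_3x\big).
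$$

We do not determine the exact power of $\log_2$. For $\varphi$, Montgomery [M] proved that the error is $\Omega_\pm(x\sqrt{\log_2x})$ and conjectured that it is $O(x\log_2x)$.

The upper bounds come from the following estimate, which requires no regularity of the values $g(p)$.

**Theorem 3.** *Let $1\le\kappa\le2$ and $C_0\ge0$. Let $g$ be a real multiplicative function with $|g(p^j)|\le2$ at all prime powers and*
$$
\sum_{u<p\le v}\frac{|g(p)|}{p}\le\kappa\log\frac{\log v}{\log u}+C_0\qquad(2\le u\le v).\tag{1}
$$
*Then, for $x$ larger than an absolute constant,*
$$
\sum_{n\le x/(\log x)^{100}}\frac{g(n)}n\,\psi\Big(\frac xn\Big)\ll_{C_0}(\log_2x)^{\kappa+1}(\log_3x)^\kappa .
$$

### Method

We extract two primes $p,q$ from $n$. A collision count, like the one in Gallagher's larger sieve [G], shows that the points $x/(pq)$ cannot concentrate modulo any $M$ of moderate size.

The sum over the smooth part of $n$ has far too long a period for this to apply. We therefore write it as the expectation of a random sum of short period, in the spirit of Maurey's empirical method. A moment inequality of Bonami's hypercontractive type shows that the random sum is very rarely large.

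Section 5 is a classical bilinear argument. Theorem 1(c) follows the method of Montgomery [M]; see [KW] for related results on twisted totients.

## 2. Preliminaries

The letters $p,q,\varpi$ denote primes, $P^+(n)$ is the largest prime factor of $n$ (with $P^+(1)=1$), and $e(t)=e^{2\pi it}$. We write $n\sim N$ for $N<n\le2N$, and $\mathbb E_{p\sim P}$ for the average over primes $p\sim P$. In Sections 2–5, implied constants depend at most on $C_0$.

For large $x$ put
$$
L=\log x,\qquad T=L^{100},\qquad J=\lceil L^{20}\rceil,\qquad H=J^2 .
$$
Let $\ell$ be the least even integer $\ge\log L$. Let $Z$ and $Q_0$ be the least powers of $2$ with
$$
Z\ge\exp(L^{3/4}),\qquad Q_0\ge\ell^{4\ell}.
$$
Note that $Q_0$ exceeds any fixed power of $L$.

**Reduction to squarefree support.** It suffices to prove
$$
\sum_{n\le D}\frac{g(n)}n\psi\Big(\frac xn\Big)\ll\ell^{\kappa+1}(\log\ell)^\kappa\qquad(x^{1/2}\le D\le x/T)\tag{2}
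$$
for $g$ supported on squarefree integers.

Indeed, for general $g$ write $n=km$ with $k$ squarefull, $m$ squarefree and $(k,m)=1$. Since $|g|\le\tau$, the terms with $k>x^{1/4}$ contribute $O(1)$. For $k\le x^{1/4}$, apply (2) to $g(m)\mu^2(m)1_{(m,k)=1}$, with $x/k$ in place of $x$ and $D=x/(kT)$. Theorem 3 follows because $\sum\tau(k)/k$ converges over squarefull $k$.

Until the end of Section 5 we assume that $g$ has squarefree support. Rankin's trick gives
$$
\sum_{\substack{n>x^{1/4}\\P^+(n)\le Z}}\frac{|g(n)|}n\le x^{-1/(4\log Z)}\prod_{\varpi\le Z}\Big(1+\frac6\varpi\Big)\ll L^{-10}.\tag{3}
$$

**Smoothing.** For a trigonometric polynomial $F$ of period $M$, let $\|F\|_A$ be the sum of the absolute values of its coefficients, and let $\|F\|_j^j=M^{-1}\int_0^M|F|^j$.

Let $\mathcal K_n(t)=n^{-1}|\sum_{j=1}^ne(jt)|^2$ be the Fejér kernel, and put
$$
\psi_H=\psi*\mathcal K_H,\qquad R=(1+\mathcal K_J)/J .
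$$
Then $\psi_H$ is real, has mean zero and degree less than $H$, and $\psi_H'=1-\mathcal K_H$. We have
$$
|\psi_H|\le\tfrac12,\qquad\|\psi_H'\|_1\le2,\qquad\|\psi_H\|_A\ll\ell,\qquad|\psi-\psi_H|\ll R.\tag{4}
$$
To see the last bound, let $\|t\|$ denote the distance from $t$ to $\mathbb Z$. Since $\mathcal K_H$ is even and $\psi$ is linear between integers,
$$
|\psi(t)-\psi_H(t)|\le\int_{\|t\|\le|s|\le1/2}\mathcal K_H(s)\,ds\ll\min\Big(1,\frac1{H\|t\|}\Big).
$$
This is $O(1/J)$ if $\|t\|\ge1/(2J)$, and otherwise $R(t)\gg1$.

The polynomial $R$ has degree less than $J$ and coefficients in $[0,2/J]$. Hence $\|R\|_A\ll1$ and $\|R\|_2\ll J^{-1/2}$.

## 3. The key estimate

### Non-concentration

**Lemma 4.** *Let $P,Q\ge2$ and $4P^2\le\xi\le x$, and let $j\ge2$ be even. Let $M$ be a positive integer with $MQ\le\pi(2P)-\pi(P)$ and $jHM\le x$. If $F(t)=\sum_{|k|\le HM}a_ke(kt/M)$, then*
$$
\mathbb E_{p\sim P}\mathbb E_{q\sim Q}\Big|F\Big(\frac\xi{pq}\Big)\Big|\ll L^{2/j}\big(\|F\|_j+Q^{-1/j}\|F\|_A\big)+\frac HQ\|F\|_A ,
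$$
*with an absolute implied constant.*

*Proof.* An integer $k$ with $0<|k|\le x$ has at most $L/\log Q$ prime factors exceeding $Q$. By Chebyshev's bound,
$$
\mathbb E_{q\sim Q}1_{q\mid k}\ll L/Q.\tag{5}
$$
Put $n=\pi(2P)-\pi(P)$ and $m_p=\lfloor\xi/p\rfloor$. Since $\xi\ge4P^2$, the $m_p$ are $n$ distinct integers in $[0,x]$. As $|F'|\le2\pi H\|F\|_A$, replacing $\xi/(pq)$ by $m_p/q$ costs $O(H\|F\|_A/Q)$.

For $0\le a<M$ and $0\le u<q$, set
$$
n_a=\#\{p\sim P:m_p\equiv a\bmod M\},\qquad n_{a,q}(u)=\#\{p\sim P:m_p\equiv a+uM\bmod qM\}.
$$
Below, $a$ runs over the classes with $n_a>0$. By periodicity and Cauchy–Schwarz,
$$
\mathbb E_p|F(m_p/q)|^{j/2}=\sum_{a,u}\frac{n_{a,q}(u)}n\Big|F\Big(\frac{a+uM}q\Big)\Big|^{j/2}\le(U_qV_q)^{1/2},
$$
where
$$
U_q=\frac qn\sum_a\frac1{n_a}\sum_un_{a,q}(u)^2,\qquad V_q=\sum_a\frac{n_a}n\cdot\frac1q\sum_u\Big|F\Big(\frac{a+uM}q\Big)\Big|^j .
$$

The sum $\sum_un_{a,q}(u)^2$ is at most the number of pairs $p,p'$ in the class $a$ with $q\mid m_p-m_{p'}$. By (5), its average over $q$ is at most $n_a+O(n_a^2L/Q)$. Hence
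$$
\mathbb E_qU_q\ll MQ/n+L\ll L.
$$

Next write $|F(t)|^j=\sum_{|k|\le jHM}b_ke(kt/M)$, so that $b_0=\|F\|_j^j$ and $\sum|b_k|\le\|F\|_A^j$. Averaging over $u$ removes every $k$ not divisible by $q$. By (5) again,
$$
\mathbb E_qV_q\ll\|F\|_j^j+\frac LQ\|F\|_A^j .
$$
Finally, Hölder's inequality and Cauchy–Schwarz give $\mathbb E_q\mathbb E_p|F(m_p/q)|\le(\mathbb E_qU_q\cdot\mathbb E_qV_q)^{1/j}$. ∎

### A moment inequality

**Lemma 5.** *Let $f$ be a real trigonometric polynomial of period $1$ and mean zero. Let $M$ be squarefree, let $c_\varpi$ be real numbers, and put*
$$
c_b=\prod_{\varpi\mid b}c_\varpi,\qquad F_{M,f}(t)=\sum_{b\mid M}c_bf(t/b).
$$
*Then*
$$
\|F_{M,f}\|_\ell\le\|f'\|_1\prod_{\varpi\mid M}\Big(1+\min\Big\{|c_\varpi|,\ \frac{|c_\varpi|}\varpi+5\ell c_\varpi^2\Big\}\Big).
$$

*Proof.* We induct on the number of prime factors of $M$, for all $f$ at once. For $M=1$, use $\|f\|_\infty\le\|f'\|_1$.

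Suppose the bound holds for $M$, and call its right side $B$. Let $p\nmid M$ and $c=c_p$. Then
$$
F_{Mp,f}(t)=F_{M,f}(t)+cF_{M,f}(t/p),
$$
so $\|F_{Mp,f}\|_\ell\le(1+|c|)B$. This suffices if $s:=2\ell|c|>1$, so assume $s\le1$.

Put $f_p(t)=p^{-1}\sum_{i\bmod p}f((t+i)/p)$. This is again a real trigonometric polynomial of period $1$ and mean zero, and $\|f_p'\|_1\le\|f'\|_1/p$. Since $M/b$ is invertible modulo $p$ for each $b\mid M$,
$$
\frac1p\sum_{i\bmod p}F_{M,f}\Big(\frac{t+iM}p\Big)=F_{M,f_p}(t).
$$
Write $F_{Mp,f}=U+W$, where
$$
U=F_{M,f}+cF_{M,f_p},\qquad W(t)=c\big(F_{M,f}(t/p)-F_{M,f_p}(t)\big).
$$
Then $U$ has period $M$ and $\sum_{i\bmod p}W(t+iM)=0$. Therefore $U^{\ell-1}W$ has mean zero.

By the induction hypothesis, $\|U\|_\ell\le\beta:=(1+|c|/p)B$ and $\|W\|_\ell\le2|c|\beta$. Since $\ell$ is even, the binomial theorem and Hölder's inequality give
$$
\|U+W\|_\ell^\ell\le\beta^\ell\Big(1+\sum_{i=2}^\ell\binom\ell i(2|c|)^i\Big)\le\beta^\ell(e^s-s)\le\beta^\ell(1+s^2).
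$$
Thus $\|U+W\|_\ell\le\beta(1+4\ell c^2)\le(1+|c|/p+5\ell c^2)B$, where we used $|c|/p\le1/4$. ∎

### Random sampling

Define
$$
S_w(t)=\sum_{P^+(b)\le w}\frac{g(b)}b\,\psi\Big(\frac tb\Big).
$$
The trivial bound from (1) is $S_w(t)\ll(\log w)^\kappa$.

**Proposition 6.** *There is an absolute constant $C$ with the following property. If*
$$
Q_0\le Q\le P^{1/2},\qquad P\le Z,\qquad2\le w\le\min(Q,P^{1/(C\ell)}),\qquad x^{3/4}\le\xi\le x,
$$
*then*
$$
\mathbb E_{p\sim P}\mathbb E_{q\sim Q}\Big|S_w\Big(\frac\xi{pq}\Big)\Big|\ll(\log\ell)^\kappa .
$$

*Proof.* **Step 1: smoothing.** Let $\widetilde S_w$ be $S_w$ with $\psi_H$ in place of $\psi$. For $b\le x^{1/4}$, apply Lemma 4 to $R$, with $M=1$, $j=2$ and $\xi/b$ in place of $\xi$. This gives
$$
\mathbb E_p\mathbb E_qR\big(\xi/(bpq)\big)\ll L(J^{-1/2}+Q^{-1/2})+H/Q\ll L^{-9}.
$$
Sum this with weights $|g(b)|/b$, and use (3) for $b>x^{1/4}$. By (4), replacing $S_w$ by $\widetilde S_w$ costs $O(L^{-7})$.

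**Step 2: a random modulus.** For $\varpi\le w$ put
$$
\delta_\varpi=\Big(\frac{\log\varpi}{\log w}\Big)^{1/2},\qquad\theta_\varpi=\min\Big(1,\frac\ell{\varpi\delta_\varpi}\Big),\qquad c_\varpi=\frac{g(\varpi)}{\varpi\theta_\varpi}.
$$
Mertens' theorem and partial summation give
$$
\sum_{\varpi\le w}\delta_\varpi/\varpi\ll1.\tag{6}
$$
Select each prime $\varpi\le w$ independently with probability $\theta_\varpi$, and let $M$ be the product of the selected primes. Put $F_M=F_{M,\psi_H}$, in the notation of Lemma 5.

A squarefree $b$ with $P^+(b)\le w$ divides $M$ with probability $\prod_{\varpi\mid b}\theta_\varpi$. So we have the exact identity
$$
\widetilde S_w(t)=\mathbb E_MF_M(t)\qquad(t\in\mathbb R).
$$
It therefore suffices to bound $\mathbb E_M\mathbb E_p\mathbb E_q|F_M(\xi/(pq))|$.

**Step 3: large moduli.** Let $s=1/\log w$. For $\varpi\le w$ we have $\varpi^s\le1+2\delta_\varpi^2\le3$. Since $\|F_M\|_\infty\le\prod_{\varpi\mid M}(1+|c_\varpi|)$,
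$$
\begin{aligned}
\mathbb E_M\big[1_{M>P^{1/4}}\|F_M\|_\infty\big]
&\le P^{-s/4}\,\mathbb E_M\prod_{\varpi\mid M}\varpi^s(1+|c_\varpi|)\\
&\le P^{-s/4}\prod_{\varpi\le w}\Big(1+\frac{2\ell\delta_\varpi}\varpi+\frac6\varpi\Big)
\le\exp\big(-C\ell/4+O(\ell)\big).
\end{aligned}
$$
The last implied constant is absolute, by (6) and Mertens' theorem. Fix $C$ so that this bound is at most $1$.

**Step 4: small moduli.** If $M\le P^{1/4}$, then $MQ\le P^{3/4}$, and Lemma 4 applies to $F_M$ with $j=\ell$. We have $L^{2/\ell}\le e^2$ and $H/Q\le Q^{-1/\ell}$. So these moduli contribute
$$
\ll\mathbb E_M\|F_M\|_\ell+Q^{-1/\ell}\,\mathbb E_M\|F_M\|_A.\tag{7}
$$

For the second term of (7),
$$
\mathbb E_M\|F_M\|_A\ll\ell\prod_{\varpi\le w}(1+2/\varpi)\ll\ell(\log Q)^2.
$$
Write $\log Q=\ell v$, so that $v\ge4\log\ell$. The second term is then $\ll\ell^3v^2e^{-v}\le v^2e^{-v/4}\ll1$.

For the first term, Lemma 5 and independence give
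$$
\mathbb E_M\|F_M\|_\ell\le2\prod_{\varpi\le w}\Big(1+\min\Big\{\frac{|g(\varpi)|}\varpi,\ \frac2{\varpi^2}+\frac{20\ell}{\varpi^2\theta_\varpi}\Big\}\Big).
$$
By (1), the primes $\varpi\le\ell$ contribute a factor $O((\log\ell)^\kappa)$. For the others use
$$
\frac\ell{\varpi^2\theta_\varpi}\le\frac\ell{\varpi^2}+\frac{\delta_\varpi}\varpi .
$$
By (6), the right side has bounded sum over $\ell<\varpi\le w$. These primes therefore contribute a bounded factor. ∎

## 4. Proof of (2): the terms with $P^+(n)\le Z$

By (3) we may drop the condition $n\le D$. In this section $P$ and $Q$ are powers of $2$, and $P^*$ is the largest power of $2$ not exceeding $P^{1/2}$. Note that $\prod_{P^*<\varpi\le2P}(1+2/\varpi)\ll1$.

For squarefree $n>1$, let $p=P^+(n)$ and define $P$ by $p\sim P$. Call $n$ *good* if it has a prime factor in $(Q_0,P^*]$. The integers that are not good contribute
$$
\ll1+\sum_{p\le Z}\frac1p\prod_{\varpi\le Q_0}\Big(1+\frac{|g(\varpi)|}\varpi\Big)\ll\ell(\log Q_0)^\kappa\ll\ell^{\kappa+1}(\log\ell)^\kappa .
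$$

For good $n$, let $q\sim Q$ be its largest prime factor in $(Q_0,P^*]$. Then $Q_0\le Q\le P^*/2$ and $2P\le Z$. Put $w=\min(Q,P^{1/(C\ell)})$. Since $P\ge\ell^{8\ell}$, we have $w\ge2$ for large $x$.

The good integers with given $P,Q$ are exactly the products
$$
n=pqrb,
$$
where $p\sim P$, $q\sim Q$, the integers $r,b$ are squarefree, $P^+(b)\le w$, and all prime factors of $r$ lie in $(w,q)\cup(P^*,p)$. This representation is unique, and the range of $b$ does not depend on $p,q,r$.

Summing over $b$ first, the contribution of $(P,Q)$ is
$$
\ll\frac1{\log P\log Q}\sum_r\frac{|g(r)|}r\,\mathbb E_{p\sim P}\mathbb E_{q\sim Q}\Big|S_w\Big(\frac{x/r}{pq}\Big)\Big|.
$$
Here, by positivity, we let $r$ run over all squarefree integers composed of primes in $(w,2Q]\cup(P^*,2P]$.

The terms $r>x^{1/4}$ contribute $O(L^{-8})$ to the sum, by (3) and the trivial bound for $S_w$. Proposition 6 applies to all other terms. Also, by (1),
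$$
\sum_r\frac{|g(r)|}r\ll\Big(\frac{\log2Q}{\log w}\Big)^\kappa\ll1+\Big(\frac{\ell\log Q}{\log P}\Big)^\kappa .
$$
Writing $P=2^i$ and $Q=2^j$, the good integers contribute in total
$$
\ll(\log\ell)^\kappa\sum_{1\le j\le i\le L}\frac{1+(\ell j/i)^\kappa}{ij}\ll(\log\ell)^\kappa(\ell^2+\ell^{\kappa+1}).
$$
This is acceptable because $\kappa\ge1$.

## 5. Proof of (2): the terms with $P^+(n)>Z$

We use the classical Vinogradov–Walfisz estimate, in the form given in [S, Lemma 3]. There is an absolute $\gamma>0$ such that, for $P,y\ge4$ and $P<P'\le2P$,
$$
\sum_{P<n\le P'}e(y/n)\ll P\exp\Big(-\gamma\frac{(\log P)^3}{(\log y)^2}\Big)+\frac{P^2}y .
$$
Hence, for $P\ge Z$, $0<|y|\le x^2$ and any interval $I\subset(P,2P]$,
$$
\sum_{n\in I}e(y/n)\ll P/T+P^2/|y|.\tag{8}
$$
(For $|y|<4$ this is trivial.)

Write $n=pm$ with $p>\max(Z,P^+(m))$. The terms with $m\le2T$ contribute $\ll\ell(\log T)^\kappa\ll\ell^{\kappa+1}$.

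Split the rest into $O(L^2)$ boxes $p\sim P$, $m\sim N$, with $P\ge Z$, $N\ge T$ and $PN\le x/T$. For each $m$, the conditions $P^+(m)<p\le D/m$ restrict $p$ to an interval $I_m\subset(P,2P]$.

By (8), $\sum_{n\sim P}R(x/(mn))\ll P/J$. So replacing $\psi$ by $\psi_H$ costs $O(L/J)$ in each box. It remains to bound, for $1\le|h|<H$,
$$
B_h=\sum_{m\sim N}\sum_{p\in I_m}\frac{g(p)g(m)}{pm}\,e\Big(\frac{hx}{pm}\Big).
$$
Apply Cauchy–Schwarz in $p$, and then extend the sum from primes to all integers:
$$
|B_h|^2\ll\frac1{PN^2}\sum_{m,m'\sim N}\tau(m)\tau(m')\Big|\sum_{n\in I_m\cap I_{m'}}e\Big(\frac{hx(m'-m)}{mm'n}\Big)\Big|.
$$
The inner sum is $O(P)$ if $m=m'$. Otherwise (8) bounds it by $O\big(P/T+PN/(T|m-m'|)\big)$. Using $2\tau(m)\tau(m')\le\tau(m)^2+\tau(m')^2$ and $\sum_{m\sim N}\tau(m)^2\ll NL^3$, we get
$$
|B_h|^2\ll L^3(1/N+L/T)\ll L^4/T.
$$
All boxes together contribute $\ll L^2(L/J+\ell L^2T^{-1/2})\ll1$. This proves (2), and hence Theorem 3. ∎

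## 6. The upper bounds in Theorems 1 and 2

For any arithmetic function with $|g|\le\tau$, put
$$
\Delta_g(x)=\frac1x\Big(\sum_{dm\le x}g(d)\,m-\frac{x^2}2\sum_{d\ge1}\frac{g(d)}{d^2}\Big).
$$
Summing over $m$ gives
$$
\Delta_g(x)=\sum_{d\ge1}\frac{g(d)}d\,\Phi\Big(\frac xd\Big),\qquad\Phi(t)=-\psi(t)-\frac{\{t\}(1-\{t\})}{2t}.
$$
We have $\Phi(t)=-t/2$ for $0<t<1$. Thus $\Phi(t)\ll\min(1,t)$, and the total variation of $\Phi$ on $(0,t]$ is $O(t)$.

Let $\mu_K=\mu*(\mu\chi)$, whose Dirichlet series is $1/\zeta_K(s)$. The classical zero-free region gives $\sum_{d>t}g(d)/d\ll\exp(-c\sqrt{\log t})$ for $g\in\{\mu,\mu\chi,\mu_K\}$. The constants are absolute for $\mu$, and depend on $K$ otherwise. For these three functions, partial summation yields
$$
\sum_{d>B}\frac{g(d)}d\,\Phi\Big(\frac yd\Big)\ll\frac yB\exp(-c\sqrt{\log B})\qquad(y>0,\ B\ge2).\tag{9}
$$

Now let $D=x/T$. Since $\Phi(t)=-\psi(t)+O(1/t)$, every $g$ satisfying the hypotheses of Theorem 3 obeys
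$$
\Delta_g(x)=\sum_{d>D}\frac{g(d)}d\,\Phi\Big(\frac xd\Big)+O_{C_0}\big(\ell^{\kappa+1}(\log\ell)^\kappa\big).\tag{10}
$$

**The case $\kappa=1$.** The functions $1$, $\mu$ and $\mu\chi$ satisfy the hypotheses of Theorem 3 with $\kappa=1$ and absolute $C_0$. They also satisfy $\sum_{d\le t}|g(d)|\ll t$.

Both statements hold for $\mu_K$ as well, with constants depending on $K$. Indeed, $|\mu_K(p^j)|\le2$, $|\mu_K(p)|=1+\chi(p)$, and $|\mu_K(d)|$ is at most the number of ideals of norm $d$.

In all four cases the sum in (10) is $O(\log T)=O(\ell)$. Hence
$$
\Delta_1(x),\ \Delta_\mu(x),\ \Delta_{\mu\chi}(x)\ll\ell^2\log\ell,\qquad\Delta_{\mu_K}(x)\ll_K\ell^2\log\ell.\tag{11}
$$
Since $\varphi=\mu*\mathrm{id}$ and $\sigma=1*\mathrm{id}$, Theorem 2 follows.

**Uniformity in $K$.** The function $\mu_K$ satisfies (1) with $\kappa=2$ and absolute $C_0$. For $g=\mu_K$, the sum in (10) equals
$$
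\sum_{ab>D}\frac{\mu(a)\mu(b)\chi(b)}{ab}\,\Phi\Big(\frac x{ab}\Big).
$$
Let $B=\exp((101\ell/c)^2)$, where $c$ is the absolute constant in (9) for $\mu$. The terms with $a\le B$ contribute $O(\log B\log T)=O(\ell^3)$.

For the remaining terms, fix $b$ and apply (9) to the sum over $a>\max(B,D/b)$. They contribute
$$
\ll L^{-101}\sum_{b\ge1}\frac{\min(T,x/b)}b\ll1.
$$
Thus, with an absolute implied constant,
$$
\Delta_{\mu_K}(x)\ll\ell^3(\log\ell)^2.\tag{12}
$$

**Application to the torus.** We use the exact generating series from [BP, Proposition 3.1 and §4], with the three cases $w_K=2,4,6$ written together. Every analytic conductor has the form $|d_K|n^2$. Let $a_i(n)$ be the number of characters of that conductor counted by $\mathcal N_i$, and put $u=w_K/2$. Then
$$
\sum_n\frac{a_0(n)}{n^s}=\frac{h_K}u\Big(\frac{\zeta(s-1)}{\zeta_K(s)}+\frac{u-1}{\zeta(s)}\Big),
$$
$$
\sum_n\frac{a_1(n)}{n^s}=\frac{h_K}u\Big((2\zeta(s)-1)\frac{\zeta(s-1)}{\zeta_K(s)}+\frac1{\zeta(s)}\sum_{k\in\mathbb Z}\frac{u1_{u\mid k}-1}{(1+|k|)^s}\Big).
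$$
The sequence $u1_{u\mid k}-1$ has bounded partial sums. So in each bracket the coefficients of the second term have summatory function $O(x)$. Therefore, uniformly in $K$,
$$
E_0(x^2)=2x\Delta_{\mu_K}(x)+O(x),\qquad E_1(x^2)=2x\big(2\Delta_{\mu\chi}(x)-\Delta_{\mu_K}(x)\big)+O(x).\tag{13}
$$
Parts (a) and (b) of Theorem 1 follow from (11)–(13). For bounded $x$ they are immediate, since $\Delta_g(x)\ll x$ whenever $|g|\le\tau$. ∎

## 7. Proof of Theorem 1(c)

Fix $K$; constants may now depend on it. Choose $k\in\{3,4\}$ with $d_K\ne-k$. For large $y$, let $N$ be the product of the primes $p\le y$ with $\chi(p)=1$ and $p\equiv-1\pmod k$. These conditions prescribe the values of two distinct primitive quadratic characters, so
$$
\sum_{p\mid N}\frac1p=\frac14\log_2y+O(1),\qquad N\le4^y .
$$
Put $U=\lceil\exp(y^3)\rceil$, $B=U/(\log U)^2$ and $\alpha=\pm1/k$. For $g\in\{\mu\chi,\mu_K\}$ we average $\Delta_g$ over the points $x_n=N(n+\alpha)$, $n\sim U$.

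By (9), the terms $d>B$ contribute $\ll4^yy^6\exp(-cy^{3/2}/2)=o(1)$ to each $\Delta_g(x_n)$. For $d\le B$, replacing $\Phi$ by $-\psi$ costs $O(B\log B/U)=o(1)$.

Let $v=(d,N)$. The sequence $n\mapsto\psi(x_n/d)$ has period $d/v$. By the identity $\sum_{i\bmod m}\psi((t+i)/m)=\psi(t)$, its mean is
$$
\frac vd\,\psi\Big(\frac{\alpha N}v\Big)=\frac vd\,\mu(N)\mu(v)\psi(\alpha).
$$
Here we used $N/v\equiv\mu(N)\mu(v)\pmod k$ and $\psi(-\alpha)=-\psi(\alpha)$.

The average over $n\sim U$ differs from this mean by $O(d/U)$. These errors total $O(B\log B/U)=o(1)$. Extending the resulting sum to all $d$ costs $O(N\log B/B)=o(1)$. With $G_p=\sum_{j\ge0}g(p^j)p^{-2j}$, we obtain
$$
\frac1U\sum_{n\sim U}\Delta_g(x_n)=-\mu(N)\psi(\alpha)\prod_{p\nmid N}G_p\prod_{p\mid N}\big(1-p(G_p-1)\big)+o(1).
$$
The first product is positive and $\asymp1$. The second product is
$$
\prod_{p\mid N}\Big(1+\frac2p-\frac1{p^3}\Big)\asymp(\log y)^{1/2}\quad\text{for }g=\mu_K,
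$$
$$
\prod_{p\mid N}\Big(1+\frac1p\Big)\asymp(\log y)^{1/4}\quad\text{for }g=\mu\chi.
$$
By (13), the average of $E_i(x_n^2)/x_n$ therefore has absolute value $\asymp(\log y)^{1/2}$, for both $i=0$ and $i=1$. Its sign can be chosen through the sign of $\alpha$. Since $\log_2(x_n^2)=(3+o(1))\log y$, Theorem 1(c) follows. ∎
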